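\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{condition}[theorem]{Condition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\eps}{\varepsilon}
\newcommand{\ev}[1]{\operatorname{#1}}
\newcommand{\tX}{\widetilde X}

\begin{document}

\title{A central limit theorem for isotropic random walks\\ in random environments at arbitrary disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study nearest neighbor random walks in i.i.d.\ random environments on $\Z^d$ whose law is invariant under lattice isometries. The disorder need not be small, and no ellipticity is required. For $d\ge5$ we prove that, under the annealed law, the diffusively rescaled walk converges to a Brownian motion with variance $\sigma^2\ge0$. If $\sigma>0$, the walk is transient and its exit law from large balls becomes uniform. For $d=4$ and $d=3$ we prove that the displacement at time $n$ is at most $n^{1/2+o(1)}$ and $n^{2/3+o(1)}$, respectively. The proofs rest on an approximate renewal property at spheres, which is established at each scale separately and is then used to pass from large scales to small ones.
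\end{abstract}

\section{Introduction}

Let $d\ge3$, let $\mathcal P$ be the set of probability distributions on the $2d$ neighbors of the origin in $\Z^d$, and let $\mu$ be a probability measure on $\mathcal P$. An environment $\omega=(\omega_y)_{y\in\Z^d}$ is sampled from $\PP=\mu^{\otimes\Z^d}$. The random walk in random environment (RWRE) is the Markov chain $X$ which jumps from $y$ to $y+e$ with probability $\omega_y(e)$. Its law $P_{\omega,x}$ when started at $x$ is the \emph{quenched} law, and $P_x=\int P_{\omega,x}\,d\PP$ is the \emph{annealed} law. Let $\G$ be the group of signed permutations of the coordinates. Our only assumption is the isotropy introduced in \cite{BK}.

\begin{condition}\label{cond}
$\mu$ is invariant under $\G$.
\end{condition}

The directionally transient regime of the RWRE is now rather well understood. The directional zero--one law for elliptic environments in $d\ge3$ is proved in \cite{O1}, and \cite{O2} shows that under uniform ellipticity directional transience implies a nonzero velocity. Isotropic walks lie outside this regime. They have no regeneration levels, and in general no invariant measure for the environment seen from the walker is known.

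The diffusive behavior of such walks has been established mainly in the perturbative case, where $\mu$ is supported in a small neighborhood of simple random walk. Bricmont and Kupiainen \cite{BK} proved a quenched central limit theorem there for $d\ge3$, and Sznitman and Zeitouni \cite{SZ} proved one for diffusions. Bolthausen and Zeitouni \cite{BZ} developed a multiscale analysis of exit laws, which was extended in \cite{BB,Ba}. All of these arguments start from smallness at a microscopic scale and propagate it upwards. Other results use special structure, such as balanced environments \cite{La}, or five coordinates that perform a simple random walk \cite{BSZ}. For a general isotropic $\mu$ we know of no bound of the form $|X_n|\le n^{1-\delta}$ in the literature. The central limit theorem without smallness is one of the problems singled out in \cite{BZ}.

Our goal is to remove the smallness assumption. We prove that for $d\ge5$ an annealed invariance principle holds for \emph{every} $\mu$ satisfying Condition \ref{cond}, with a variance $\sigma^2$ which is bounded in terms of $d$ alone (Theorem \ref{Th_CLT}). In particular the walk is never superdiffusive, and it has no non-Gaussian limit on the diffusive scale. For $d=3,4$ we obtain upper bounds on the displacement, and the exponent for $d=4$ is the diffusive one (Theorem \ref{Th_Low}).

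Two things are not proved here. First, $\sigma$ may vanish. This cannot be avoided under Condition \ref{cond} alone, since two neighbors pointing at each other trap the walk. Under uniform ellipticity one expects $\sigma>0$. By Theorem \ref{Th_CLT}, this would imply transience, a question going back to \cite{Ka}. Second, our quenched statement needs a starting point spread over a ball of radius $n^\beta$, with $\beta>2/d$.

The idea is as follows. Two paths of length $N$ rarely meet if their relative position is spread over much more than $N^2$ sites. We show that a walk which travels a distance $N^{2/d+\eps}$ in time $N$ has many opportunities to continue along an independent path that avoids its past, and that as a consequence it forgets its past. No information on smaller scales is used. The induction then runs downwards: a walk that is fast at one scale is at least as fast, in the diffusive sense, at much smaller scales.

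We borrow several tools. Gluing paths which use disjoint parts of the environment is the basis of \cite{ZM}. The device of anchoring an independent path on the walk, cutting at the first contact, and controlling the anchor by maxima of posterior martingales is taken from \cite{O1}, where it is applied to directionally transient walks. Comparison with a concatenation of independent pieces is central in the work \cite{ES,EK} on weakly self-interacting walks in high dimension. The passage from annealed to quenched statements by a variance bound follows \cite{BS}.

The article is organized as follows. Section \ref{S_Basic} contains the notation, the renewal proposition and the main results. In Section \ref{S_Prelim} we describe the gluing, and prove that the walk cannot be confined to a thin set. Section \ref{S_NoReturn} shows that a fast walk does not return to its past, and Section \ref{S_Renewal} deduces the renewal proposition. Scales are compared in Section \ref{S_Scales}, and the theorems are proved in Section \ref{S_Final}. Two elementary facts are left to the appendix.

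\section{Basic notation and main result}\label{S_Basic}

\noindent\textbf{Sets and paths:} $|x|$ is the Euclidean norm, and $V_r=\{x\in\Z^d:|x|\le r\}$. The first exit time of $X$ from $V_r$ is $\tau(r)$. We write $X[s,t]$ both for a piece of the path and for the set of its points. The rescaled path is $X^{(n)}_t=n^{-1/2}X_{nt}$, $t\ge0$, with linear interpolation. $B$ is a standard Brownian motion in $\mathbb R^d$. We write $\nu(f)$ for the integral of $f$ with respect to a measure $\nu$.

\medskip\noindent\textbf{The random environment:} We use $P_x$ also for the joint law of $\omega$ and $X$. A walk with law $P_z$, in an environment of its own, is called \emph{fresh}. In Sections \ref{S_Prelim}--\ref{S_Scales} and in Proposition \ref{Prop_Main} we assume that
\begin{equation}\label{exit}
\text{almost surely, the walk leaves every finite set.}
\end{equation}
This holds for elliptic $\mu$. If it fails, the walk is almost surely bounded (Lemma \ref{Le_Closed}).

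\medskip\noindent\textbf{Histories:} Suppose that we have observed an initial piece of $X$, and possibly finitely many other finite pieces of walks which use $\omega$. We call these observations a \emph{history} $\eta$. Its \emph{revealed set} $A$ is a finite set containing all sites $y$ at which $\omega_y$ was used. Given $\eta$, the variables $\omega_y$ are still independent, and they have law $\mu$ for $y\notin A$. We write $P^\eta$ for the conditional law of $\omega$ and of the continuation of $X$.

\medskip
Our main technical result says that the walk starts afresh when it leaves a large ball, unless it needs a long time to do so.

\begin{proposition}\label{Prop_Main}
Let $d\ge3$ and $0<\eps\le1/15$. There is $c>0$ such that the following holds for $N$ large and $N^{2/d+\eps}\le\ell_0\le N$. There are radii $\ell_0\le\ell<\ell'\le(1+N^{-c})\ell_0$, and a coupling of two walks $X,Y$ of law $P_0$ with a random point $Z\in V_{\ell'}\setminus V_\ell$, such that:
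\begin{enumerate}
\item[a)] $Y$ is independent of $(\tau(\ell),Z)$, and the law of $Z$ is invariant under $\G$.
\item[b)] Outside an event of probability $N^{-c}$, either $\tau(\ell)>N$, or $\tau(\ell')-\tau(\ell)\le N^{1-c}$ and there is $s\le N^{1-c}$ with
\[
X_{\tau(\ell')+t}=Z+Y_{s+t},\qquad 0\le t\le N.
\]
\end{enumerate}
\end{proposition}

The following theorem is the main result of the paper.

\begin{theorem}\label{Th_CLT}
Let $d\ge5$ and assume Condition \ref{cond}. There is $\sigma=\sigma(\mu)\ge0$, bounded by a constant depending only on $d$, such that:
\begin{enumerate}
\item[a)] Under $P_0$, $X^{(n)}$ converges in law to $\sigma B$, locally uniformly.
\item[b)] For $2/d<\beta<1/2$ and $\PP$-a.e.\ $\omega$, the same convergence holds under the laws $|V_{n^\beta}|^{-1}\sum_{x\in V_{n^\beta}}P_{\omega,x}$.
\item[c)] If $\sigma>0$, then $|X_n|\to\infty$, $P_0$-a.s.
\end{enumerate}
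\end{theorem}

The continuous mapping theorem gives the following consequence for exit laws.

\begin{corollary}
If $d\ge5$ and $\sigma>0$, the law of $X_{\tau(L)}/L$ under $P_0$ converges to the uniform distribution on the unit sphere. For $\PP$-a.e.\ $\omega$, so does its quenched law when $X_0$ is uniform in $V_{L^\gamma}$, for any fixed $\gamma\in(4/d,1)$.
\end{corollary}

\begin{theorem}\label{Th_Low}
Let $d\in\{3,4\}$ and assume Condition \ref{cond}. For every $\eps>0$,
\[
\lim_{n\to\infty}n^{-2/d-\eps}\max_{t\le n}|X_t|=0,\qquad P_0\text{-a.s.}
\]
\end{theorem}

Constants $C,c$, and the meaning of ``large'', depend only on $d$ and $\eps$ unless we say otherwise. In particular they do not depend on $\mu$. A quantity is \emph{negligible} if it is at most $N^{-c}$ for some such $c>0$ and all large $N$. Negligible quantities stay negligible when we take square roots or multiply by powers of $\log N$.

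\section{Preliminaries}\label{S_Prelim}

\subsection{Planting a fresh path}\label{S_Plant}

Fix a history $\eta$ with revealed set $A$. In this subsection, time is counted from the end of the history. Let $\tau$ be an almost surely finite stopping time of $X$, and let $E\subset\Z^d$ be finite. An \emph{anchor} is a function $Z$ of $X[0,\tau]$, with values in $E\cup\{\partial\}$, such that $Z\in X[0,\tau]$ unless $Z=\partial$. For $z\in E$ put
\[
m_t(z)=P^\eta\big(Z=z\,\big|\,X[0,t\wedge\tau]\big),\qquad m^*(z)=\max_t m_t(z).
\]
The next lemma is a version of the posterior maxima estimate of \cite{O1}.

\begin{lemma}\label{Le_Post}
$M=\sum_{z\in E}m^*(z)$ satisfies $\|M\|_{L^2(P^\eta)}\le C\log(|E|+2)$.
\end{lemma}

\begin{proof}
Let $M_t=\sum_z\max_{s\le t}m_s(z)$ and $M_{-1}=0$. By Doob's inequality, the maximum of a $[0,1]$-valued martingale started at $m$ has mean at most $m+m\log(1/m)$. Hence the conditional mean of $M-M_{t-1}$ given $X[0,t]$ is at most
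\[
\sum_z m_t(z)\big(1+\log(1/m_t(z))\big)\le \Lambda:=1+\log(|E|+1).
\]
Since $M^2\le2\sum_t(M_t-M_{t-1})(M-M_{t-1})$, we get $P^\eta(M^2)\le2\Lambda P^\eta(M)\le2\Lambda^2$.
\end{proof}

We add a second walk $Y$ in two different ways. Under the measure $I$, the walk $X$ has law $P^\eta$, restricted to $\{Z\ne\partial\}$, and given $X$ the walk $Y$ is fresh and starts at $Z$. Under $P^\eta_z$, the pair $(\omega,X)$ has law $P^\eta$, and $Y$ starts at $z$ and moves in the \emph{same} environment, independently of $X$ given $\omega$.

Let $\theta$ be an almost surely finite stopping time of $Y$, and put
\begin{gather*}
T=\inf\{t\le\tau:X_t\in Y[0,\theta]\},\qquad
\zeta=\inf\{n\ge0:Y_n\in A\cup X[0,T)\},\\
\rho=\inf\{n\ge0:Y_n\in X[0,\tau]\}.
\end{gather*}
On $\{T<\infty\}$, the event $\theta<\zeta$ means exactly that $Y[0,\theta]$ avoids $A$. If $\rho<\infty$, let $t^*$ be the first time with $X_{t^*}=Y_\rho$. The \emph{glued path} $\tX$ consists of $X[0,t^*]$ followed by $Y[\rho,\infty)$. Define the measures
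\[
\nu=\sum_{z\in E}m_T(z)\,1_{\{T<\infty,\ \theta<\zeta\}}\,P^\eta_z,
\qquad
\nu^*=\sum_{z\in E}m^*(z)\,1_{\{\rho<\infty\}}\,P^\eta_z .
\]
We call $\nu$ the \emph{planted measure}. If $T<\infty$ then $\rho\le\theta$ and $T\le t^*$. In particular $\nu\le\nu^*$.

\begin{lemma}\label{Le_Plant}
\begin{enumerate}
\item[a)] The pair $(X[0,T],Y[0,\zeta])$ has the same distribution under $\nu$ as under $I$ restricted to $\{\theta<\zeta\}$.
\item[b)] For every bounded function $G$ of the environment and the path,
\[
\nu^*\big(|G(\omega,\tX)|\big)\le C\log(|E|+2)\,\|G\|_{L^2(P^\eta)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
a) Under $I$ we have $T\le\tau$, because $Y_0=Z\in X[0,\tau]$. Let $\gamma,\gamma'$ be finite paths, with $\gamma'$ starting at $z$, such that $X[0,T]=\gamma$ and $Y[0,n]=\gamma'$ imply $\theta\le n\le\zeta$ and $\theta<\zeta$. The $I$-measure of this event is
\[
P^\eta(X\text{ begins with }\gamma)\;m_T(z)\;P_z(Y\text{ begins with }\gamma').
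\]
The sites from which $\gamma'$ makes a step lie outside $A$, and are not used by $\gamma$. So the product of the two probabilities is the $P_z^\eta$-probability that $X$ begins with $\gamma$ and $Y$ begins with $\gamma'$. Events of this form determine the two distributions.

b) Let $G_t$ be the quenched conditional expectation of $|G|$ given $X[0,t]$. Given $\omega$ and $X$, the time $\rho$ is a stopping time of $Y$. So the conditional expectation of $|G(\omega,\tX)|$ given $\omega$, $X$ and $Y[0,\rho]$ is $G_{t^*}$. Therefore $\nu^*(|G(\omega,\tX)|)\le P^\eta(M\sup_tG_t)$. Now use the Cauchy--Schwarz inequality, Lemma \ref{Le_Post}, and Doob's inequality $\|\sup_tG_t\|_2\le2\|G\|_2$.
\end{proof}

\subsection{Leaving a thin set}

We use Pl\"unnecke's inequality \cite[Section 6.5]{TV}: if $H,\Gamma$ are finite nonempty subsets of $\Z^d$ with $|H+\Gamma|\le\lambda|H|$, then the $k$-fold sumset $\Gamma+\dots+\Gamma$ has at most $\lambda^k|H|$ points.

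\begin{lemma}\label{Le_Escape}
For $\alpha>0$ there is $C=C(d,\alpha)$ such that the following holds for $w\ge C$ and $r\le w^d$. Let $\eta$ be a history with $A\subset V_r$ and with current position in $V_{r+1}$. If $H\subset\Z^d$ and $|H|\le w^{d-\alpha}$, then
\[
P^\eta\big(X\text{ visits }V_{r+w}\setminus(V_r\cup H)\text{ before }\tau(r+w)\big)\ge(\log w)^{-C}.
\]
\end{lemma}

\begin{proof}
Choose $k$ with $\alpha\,(2d/(2d-1))^k>d$. Put $v=\lfloor w/(10k\sqrt d)\rfloor$ and $q=1/(2|\G|)$. Let $\theta_0$ be the first time at which $|Y-Y_0|_\infty=v$. Define $H_0=H$ and
\[
H_i=\{z:P_z(Y[0,\theta_0]\subset H_{i-1})\ge1-q\}\subset H_{i-1}.
\]

We first show that $H_k=\emptyset$. If $z\in H_i$, then by Condition \ref{cond}, with $P_0$-probability at least $1/2$ we have $z+gY[0,\theta_0]\subset H_{i-1}$ for all $g\in\G$ simultaneously. So there are a path $\gamma$ from $0$ to sup-distance $v$ and a set $H'\subset H_i$, with $|H'|\ge|H_i|/2$, such that
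\[
H'+\Gamma\subset H_{i-1},\qquad \Gamma=\bigcup_{g\in\G}g\gamma .
\]
For every coordinate $a$ and every integer $|s|\le v$, the set $\Gamma$ contains a point $y$ with $y_a=s$. It also contains the point obtained from $y$ by changing the signs of all other coordinates. The sum of these two points is $2se_a$. Hence the $2d$-fold sumset of $\Gamma$ has at least $v^d$ points. If $H_i\neq\emptyset$, Pl\"unnecke's inequality gives $v^d\le|H_{i-1}|^{2d}/|H'|^{2d-1}$. Thus in all cases
\[
\frac{|H_i|}{v^d}\le2\Big(\frac{|H_{i-1}|}{v^d}\Big)^{2d/(2d-1)} .
\]
By the choice of $k$, $|H_k|<1$ for $w$ large.

Next put
\[
\ev{Sh}_i=\big\{z:\big||z|-r-w/2\big|\le1+(k-i)\sqrt d\,v\big\}\subset V_{r+w}\setminus V_r .
\]
Let $p_i$ be the $P^\eta$-probability that $X$ visits $\ev{Sh}_i\setminus H_i$ before $\tau=\tau(r+w)$. Then $p_k=1$. For $i\ge1$, take as anchor the first point of $\ev{Sh}_i\setminus H_i$ visited before $\tau$. Let $\theta$ be the minimum of $\theta_0$ and the exit time of $Y$ from $H_{i-1}$. The path $Y[0,\theta]$ stays in $\ev{Sh}_{i-1}$, so it avoids $A$. It ends outside $H_{i-1}$ with probability at least $q$. By Lemma \ref{Le_Plant} a),
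\[
\nu(Y_\theta\in\ev{Sh}_{i-1}\setminus H_{i-1})\ge qp_i .
\]
On this event, $\tX$ visits $\ev{Sh}_{i-1}\setminus H_{i-1}$ before leaving $V_{r+w}$. So Lemma \ref{Le_Plant} b) gives $qp_i\le C(\log w)\sqrt{p_{i-1}}$. Iterating $k$ times, $p_0\ge(\log w)^{-C}$.
\end{proof}

\subsection{The annulus, replicas and anchors}\label{S_Annulus}

Until the end of Section \ref{S_Renewal} we fix $\eps,N,\ell_0$ as in Proposition \ref{Prop_Main}, and set
\[
\alpha=\frac{\eps}{10},\quad W=N^{2/d+5\alpha},\quad J=\lfloor N^\alpha\rfloor,\quad
k_*=\lceil9/\alpha\rceil,\quad S=\lfloor N^{\alpha/(4k_*+4)}\rfloor .
\]
Consider $\lfloor N^{3\alpha}\rfloor$ consecutive annuli of width $JW$, the first one starting at radius $\ell_0$. For any path, at most $N^\alpha+1$ of them are reached by time $N$ and then take more than $N^{1-\alpha}$ steps to cross. So one of them, with radii $\ell$ and $\ell'=\ell+JW\le(1+N^{-\alpha})\ell_0$, satisfies
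\begin{equation}\label{fast}
P_0\big(\tau(\ell)\le N,\ \tau(\ell')-\tau(\ell)>N^{1-\alpha}\big)\le2N^{-2\alpha}.
\end{equation}
For the \emph{levels} $j=0,\dots,J$ put
\[
r_j=\ell+jW,\qquad\tau_j=\tau(r_j),\qquad R_j=X[0,\tau_j),\qquad
\mathcal K_j=\sigma\big(\omega|_{V_{r_j}},\,X[0,\tau_j]\big).
\]
The exit time of $Y$ from $V_{r_j}$ is $\tau_j^Y$. Let $Q$ be the restriction of $P_0$ to $\{\tau_0\le N\}$, without normalization.

For a bounded functional $F$ of the path, let $F_j=P_0(F\mid\mathcal K_j)$. We view $F_j$ as a function of the environment and the path. It is obtained by resampling the environment outside $V_{r_j}$ and averaging over the continuation after $\tau_j$.

\medskip\noindent\textbf{Replicas:} The $\sigma$-field $\mathcal K_j$ reveals too many sites for our purposes, so we estimate $F_j$ from a few paths. The \emph{replicas launched at level $j_0$} are $S$ continuations of $X[0,\tau_{j_0}]$. Each of them moves in an environment that agrees with $\omega$ on $V_{r_{j_0}}$ and is resampled independently outside. Each is observed until $2N$ steps after its exit from $V_{r_J}$. Given $\mathcal K_{j_0}$, the replicas and the true continuation are independent and identically distributed.

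For $j\ge j_0$, the path $X[0,\tau_j]$ together with these replicas forms a \emph{history at level $j$}. Its revealed set $A\subset V_{r_j}$ consists of $R_j$ and the sites of $V_{r_{j_0}}$ visited by the replicas. By (\ref{fast}),
\begin{equation}\label{thin}
Q(|A|>N^{1+\alpha})\le2(S+1)N^{-2\alpha}\le N^{-\alpha}.
\end{equation}

\begin{lemma}\label{Le_Replica}
Let $F\in[0,1]$ depend on $X[0,\tau_J+2N]$, and let $j_0<\dots<j_S$ be levels. Let $a_s$ be the average of $F$ over the replicas launched at level $j_{s-1}$. Then $Q(a_s)=Q(F)$, and
\[
\frac1S\sum_{s=1}^S\|F_{j_s}-a_s\|_{L^2(Q)}\le2S^{-1/2}.
\]
\end{lemma}

\begin{proof}
Given $\mathcal K_{j_{s-1}}$, the variable $a_s$ has mean $F_{j_{s-1}}$ and variance at most $1/S$. Moreover $(F_j)$ is a martingale, so $\sum_s\|F_{j_s}-F_{j_{s-1}}\|^2_{L^2(Q)}\le1$.
\end{proof}

\noindent\textbf{Anchors:} Let $\eta$ be a history at level $j\le J-2$. Put
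\[
H=\{z:P_z(Y[0,3N]\cap A\ne\emptyset)>N^{-\alpha}\}.
\]
Let $Z$ be the first point of $V_{r_{j+1}}\setminus(V_{r_j}\cup H)$ visited by $X$ before $\tau=\tau_{j+1}$, and let $Z=\partial$ if there is no such point. We use the construction of Section \ref{S_Plant} with this anchor. From now on $X$ and $\tX$ are regarded as continuing the observed path, so that $\tau_i$, $R_i$ and $F$ make sense for both. The set $X[0,T)$ of Section \ref{S_Plant} becomes $X[\tau_j,T)$. The \emph{defect} of $\eta$ is
\[
\Delta(\eta)=1-I\big(\tau_J^Y\le N^{1-\alpha/2},\ Y[0,3N]\cap A=\emptyset\big).
\]

\begin{lemma}\label{Le_Defect}
$Q(\Delta(\eta))\le N^{-\alpha/3}$ for $N$ large.
\end{lemma}

\begin{proof}
By translation invariance, $\sum_zP_z(Y_t\in A)=|A|$ for every $t$. So if $|A|\le N^{1+\alpha}$, then $|H|\le4N^{2+2\alpha}\le w^{d-\alpha}$, where $w=N^{2/d+4\alpha}$. The annulus between $r_j$ and $r_{j+1}$ contains $\lfloor N^\alpha\rfloor$ consecutive annuli of width $w$. Apply Lemma \ref{Le_Escape} in each of them, conditionally on what has been observed before. This gives $P^\eta(Z=\partial)\le1/N$. Since $Z\notin H$, we also have $I(Y[0,3N]\cap A\ne\emptyset)\le N^{-\alpha}$.

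It remains to bound $\tau_J^Y$. For $t<N$, apply Lemma \ref{Le_Plant} a) with $\theta=t\wedge\tau^Y_J$. This yields
\[
I(\tau_J^Y>t)\le N^{-\alpha}+\nu^*(\rho\le t<\tau_J^Y).
\]
The measure $\nu^*$ does not depend on $t$. Put $G=(\tau_J-\tau_j)\wedge N$. The number of $t<N$ with $\rho\le t<\tau_J^Y$ is at most $G(\tX)+1$. Summing over $t$ and using Lemma \ref{Le_Plant} b),
\[
I(\tau_J^Y\wedge N)\le 2N^{1-\alpha}+C(\log N)\,\|G+1\|_{L^2(P^\eta)}.
\]
By (\ref{fast}), $\|G\|_{L^2(Q)}\le3N^{1-\alpha}$. Hence the $Q$-mean of $I(\tau_J^Y>N^{1-\alpha/2})$ is at most $CN^{-\alpha/2}\log N$. Together with (\ref{thin}), this proves the lemma.
\end{proof}

For a level $j'\ge j+2$, the planted measure \emph{with horizon $j'$} is the measure $\nu$ for $\theta=\tau^Y_{j'}$. The exit time of $\tX$ from $V_{r_{j'}}$ then corresponds to the time $\theta$ of $Y$. We record three properties. By Lemma \ref{Le_Plant},
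\begin{gather}
\nu(|G(\omega,\tX)|)\le C(\log N)\,\|G\|_{L^2(P^\eta)},\label{P1}\\
1-\Delta(\eta)\le\nu(1)\le1,\qquad\nu(\zeta\le\theta+2N,\ Y_\zeta\in A)\le\Delta(\eta).\label{P2}
\end{gather}
The density of $\nu$ depends only on $X[0,\tau]$ and $Y[0,\theta]$, and these use only the environment in $V_{r_{j'}}$. Hence, for bounded path functionals $F$,
\begin{equation}\label{P3}
\nu(F(\tX))=\nu(F_{j'}(\omega,\tX)).
\end{equation}

\section{The walk does not return}\label{S_NoReturn}

By construction, a planted path avoids the distant past. It may however come back to the point where it was attached, and then follow the old path backwards. In this section we exclude this.

\begin{proposition}\label{Prop_NoReturn}
There is an integer $b_*\ge1$ with $S(b_*+1)\le J$ such that, uniformly in $0\le j\le J-b_*$,
\[
Q\big(X\text{ visits }R_j\text{ during }[\tau_{j+b_*},\tau_J+N]\big)\quad\text{is negligible.}
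\]
\end{proposition}

Informally, the proof runs as follows. Gluing produces levels, called gates, with two properties. The walk does not backtrack across a gate on its way out, and a returning walk cannot jump over it. A returning walk must therefore land on a point of the outgoing path. From there, by the Markov property, it has a fair chance of being sent outwards again. If a return takes time $t$, then crossing many gates takes much longer than $t$. A bounded number of repetitions of this argument brings the return time up to $2N$.

\subsection{Gates}

Fix levels $j$ and $j'\ge j+3$, and define
\begin{align*}
\ev{Valve}_j&=\{X\text{ does not visit }R_j\text{ during }[\tau_{j+1},\tau_{j'}]\},\\
\ev{Jump}_j&=\{X\text{ visits }R_{j+2}\text{ during }[\tau_{j'},\tau_{j'}+2N],\\
&\qquad\text{and the first such visit is to a point of }R_{j+1}\},\\
\ev{Gate}_j&=\ev{Valve}_j\cap\{P_0(\ev{Jump}_j\mid\mathcal K_{j'})\le N^{-\alpha/4}\}.
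\end{align*}
The event $\ev{Gate}_j$ belongs to $\mathcal K_{j'}$. Put $p_N=(\log N)^{-7}$.

\begin{lemma}\label{Le_Gate}
Let $\eta$ be a history at level $j$. Then $Q(P^\eta(\ev{Gate}_j)<2p_N)$ is negligible.
\end{lemma}

\begin{proof}
Let $U$ be the event that $X$ does not visit $R_j$ during $[\tau_{j+1},\tau_{j+2}]$. Consider the planted measure for $\eta$ with horizon $j+2$. During $[\tau_{j+1},\tau_{j+2}]$ the glued path follows $Y[0,\theta]$, which avoids $A\supset R_j$. So $\tX\in U$. By (\ref{P1}) and (\ref{P2}),
\begin{equation}\label{shortvalve}
P^\eta(U)\ge c(\log N)^{-2}\qquad\text{if }\Delta(\eta)\le1/2 .
\end{equation}

Extend $\eta$ to the history $\eta'$ at level $j+1$, with revealed set $A'$. Let $\tau$ be the minimum of $\tau_{j+2}$ and the first visit to $R_j$ after $\tau_{j+1}$. Keep the anchor of $\eta'$ if it is visited by time $\tau$, and replace it by $\partial$ otherwise. Let $\nu'$ be the planted measure for this anchor, with horizon $j'$. The change only restricts $I$, and it has no effect on $U$. Therefore (\ref{P1}), (\ref{P3}) and the second bound in (\ref{P2}) hold for $\nu'$ and $\eta'$, and
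\[
\nu'(1)\ge P^{\eta'}(U)-\Delta(\eta').
\]

We have $\tX\in\ev{Valve}_j$, $\nu'$-a.e. Indeed, $X$ avoids $R_j$ during $[\tau_{j+1},t^*)$ since $t^*\le\tau$, and $Y[\rho,\theta]$ avoids $A'$. Next, the set $R_{j+2}$ of the glued path contains $X[\tau_{j+1},T)$, and $R_{j+1}\subset A'$. So $\tX\in\ev{Jump}_j$ implies $\zeta\le\theta+2N$ and $Y_\zeta\in A'$. By (\ref{P2}), (\ref{P3}) and Markov's inequality,
\[
\nu'\big((\omega,\tX)\in\ev{Gate}_j\big)\ge P^{\eta'}(U)-2N^{\alpha/4}\Delta(\eta').
\]
Apply (\ref{P1}) and average over $\eta'$. This gives
\[
C(\log N)\,P^\eta(\ev{Gate}_j)^{1/2}\ge P^\eta(U)-2N^{\alpha/4}P^\eta(\Delta(\eta')).
\]
By Lemma \ref{Le_Defect}, the last term has negligible $Q$-mean. By (\ref{shortvalve}), we conclude that $P^\eta(\ev{Gate}_j)\ge c(\log N)^{-6}$ outside a set of negligible measure.
\end{proof}

\subsection{Induction on the return time}

We say that $\ev{Cond}(t,b)$ holds if, uniformly in $0\le j\le J-b$,
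\[
Q\big(X\text{ visits }R_j\text{ during }[\tau_i,\tau_i+t]\text{ for every }i\in[j,j+b]\big)\quad\text{is negligible.}
\]
$\ev{Cond}(1,1)$ is trivial, since $X_{\tau_{j+1}}$ is at distance more than $W$ from $R_j$. Put $n=\lfloor N^{\alpha/4}\rfloor$.

\begin{lemma}\label{Le_Step}
$\ev{Cond}(t,b)$ implies $\ev{Cond}(t',b')$, where
\[
t'=\min(2N,\,t\lfloor N^{\alpha/8}\rfloor),\qquad b'=S(2n+b+2).
\]
\end{lemma}

\begin{proof}
\textbf{One block.} Let $j'=j_0+2n+b+2\le J$. We consider the gates with horizon $j'$ at the levels in $\mathcal J=\{j_0,j_0+2,\dots,j_0+2n-2\}$. Define
\begin{align*}
\ev{Many}&=\{\ev{Gate}_j\text{ occurs for at least }p_Nn/2\text{ levels }j\in\mathcal J\},\\
\ev{Ret}&=\{X\text{ visits }R_{j_0}\text{ during }[\tau_{j'},\tau_{j'}+t']\}.
\end{align*}
Let $\eta$ be the history at level $j_0$, with replicas launched at that level. By Lemma \ref{Le_Gate} and Markov's inequality, the mean number of gates under $P^\eta$ is at least $p_Nn$, outside a negligible set of $\eta$. The number of gates is at most $n$, so
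\begin{equation}\label{many}
Q\big(P^\eta(\ev{Many})<p_N/2\big)\quad\text{is negligible.}
\end{equation}
We claim that
\begin{equation}\label{manyret}
Q(\ev{Many}\cap\ev{Ret})\quad\text{is negligible.}
\end{equation}

Call a site $y$ \emph{slow for $j$} if $P_{\omega,y}(X[0,t]\cap R_j=\emptyset)\ge N^{-\alpha/16}$, where the set $R_j$ is held fixed. Let $\ev{Bad}_j$ be the event that some $X_s$ with $\tau_{j+1}\le s<\tau_{j+2}$ is not slow for $j$.

By $\ev{Cond}(t,b)$ at level $j+2$, outside a negligible event there is $i\in[j+2,j']$ such that $R_j$ is not visited during $[\tau_i,\tau_i+t]$. If $\ev{Valve}_j$ also occurs, then $R_j$ is not visited during $[\tau_{j+1},\tau_{j+2}+t]$. By the quenched Markov property at the first time $s$ as in $\ev{Bad}_j$, the probability that this happens together with $\ev{Bad}_j$ is at most $N^{-\alpha/16}$. So $Q(\ev{Gate}_j\cap\ev{Bad}_j)$ is negligible. Also $Q(\ev{Gate}_j\cap\ev{Jump}_j)\le N^{-\alpha/4}$ by definition. By Markov's inequality, outside a negligible event,
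\begin{equation}\label{fewbad}
\ev{Gate}_j\cap(\ev{Bad}_j\cup\ev{Jump}_j)\ \text{occurs for at most }p_Nn/4\text{ levels }j\in\mathcal J.
\end{equation}

Let $\sigma_j$ be the first time after $\tau_{j'}$ at which $X$ is in $R_{j+2}$. Thus $\sigma_j\le\sigma_{j-2}$, and $\ev{Ret}=\{\sigma_{j_0-2}\le\tau_{j'}+t'\}$. Call $j\in\mathcal J$ a \emph{trial} if $\sigma_j<\infty$ and $X_{\sigma_j}$ is slow for $j$. Call the trial \emph{successful} if $\sigma_{j-2}>\sigma_j+t$. Trials take place in decreasing order of $j$, and each is decided by the time the next one starts. Given $\omega$ and the past, each succeeds with probability at least $N^{-\alpha/16}$.

On $\ev{Ret}$, suppose that $\ev{Gate}_j$ occurs but neither $\ev{Jump}_j$ nor $\ev{Bad}_j$ does. Then $X_{\sigma_j}\in R_{j+2}\setminus R_{j+1}$, so $j$ is a trial. Hence on $\ev{Many}\cap\ev{Ret}$, if (\ref{fewbad}) holds, there are at least $p_Nn/4$ trials. On $\ev{Ret}$, at most $t'/t\le N^{\alpha/8}$ trials are successful. The probability that both happen is at most the probability that a binomial variable of mean at least $p_NN^{3\alpha/16}/5$ does not exceed $N^{\alpha/8}$. This is negligible, and (\ref{manyret}) follows.

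\medskip\noindent\textbf{Many blocks.} Fix $j\le J-b'$, and let $F$ be the indicator of the event in $\ev{Cond}(t',b')$. Divide $[j,j+b']$ into $S$ blocks of $2n+b+2$ levels. By Lemma \ref{Le_Replica}, there is a block $[j_0,j']$ for which $\|F_{j'}-a\|_{L^2(Q)}$ is negligible. Here $a$ is the average of $F$ over the replicas launched at $j_0$, so it is a function of $\eta$.

For this block $F\le1_{\ev{Ret}}$, because $R_j\subset R_{j_0}$. Since $\ev{Many}\in\mathcal K_{j'}$,
\[
Q\big(a\,P^\eta(\ev{Many})\big)=Q(a\,1_{\ev{Many}})\le Q(\ev{Many}\cap\ev{Ret})+\|F_{j'}-a\|_{L^2(Q)} .
\]
The right side is negligible by (\ref{manyret}). By (\ref{many}), so is $Q(a)=Q(F)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop_NoReturn}]
Apply Lemma \ref{Le_Step} $k_*$ times, starting from $\ev{Cond}(1,1)$. This gives $\ev{Cond}(2N,b_*)$ with $b_*\le CS^{k_*}n$. In particular $S(b_*+1)\le CN^{\alpha/2}\le J$. So, outside a negligible event, there is $i\in[j,j+b_*]$ such that $R_j$ is not visited during $[\tau_i,\tau_i+2N]$. If $\tau_J-\tau_0\le N$, this interval contains $[\tau_{j+b_*},\tau_J+N]$. Now use (\ref{fast}).
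\end{proof}

\section{Proof of Proposition \ref{Prop_Main}}\label{S_Renewal}

Put $j_s=s(b_*+1)$ for $s=0,\dots,S$. On $\{\tau_0\le N\}$ we define $Z$ by the following experiment. Choose $s$ uniformly in $\{1,\dots,S\}$. Sample the history $\eta$ at level $j_{s-1}$, with replicas launched at that level, and let $Z$ be its anchor. If this anchor is $\partial$, or if $\tau_0>N$, let $Z=X_{\tau_0}$. We retain only the joint law of $(\tau_0,Z)$. The experiment commutes with $\G$, so the law of $Z$ is $\G$-invariant.

Let $F=\Phi(\tau_0,X[\tau_J,\tau_J+N])$, with $\Phi\in[0,1]$ arbitrary, and write $F^Y=\Phi(\tau_0,Y[\tau_J^Y,\tau^Y_J+N])$. Fix $s$. Put $j=j_{s-1}$ and $j'=j_s$, and let $\nu$ be the planted measure for $\eta$ with horizon $j'$. Then $F(\tX)=F^Y$, $\nu$-a.e. By (\ref{P3}) and (\ref{P1}), with $a_s$ as in Lemma \ref{Le_Replica},
\begin{equation}\label{value}
|\nu(F^Y)-a_s\,\nu(1)|\le C(\log N)\,\|F_{j'}-a_s\|_{L^2(P^\eta)} .
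\end{equation}

We next compare $\nu$ with $I$. Let $\ev{Free}=\{\zeta>\tau^Y_J+N\}$. By Lemma \ref{Le_Plant} a), the two measures give the same mass to $\ev{Free}$, and the same integral to $F^Y1_{\ev{Free}}$. On the event in the definition of $\Delta(\eta)$ we have $\theta<\zeta$, and either $\ev{Free}$ occurs, or $\zeta\le\tau_J^Y+N$ and $Y_\zeta\in X[\tau_j,T)$. In the second case the glued path visits its own set $R_{j+1}$ during $[\tau_{j'},\tau_J+N]$. So Lemma \ref{Le_Plant} a) and (\ref{P1}) give
\[
1-\nu(\ev{Free})\le\Delta(\eta)+C(\log N)\,P^\eta\big(X\text{ visits }R_{j+1}\text{ during }[\tau_{j'},\tau_J+N]\big)^{1/2}.
\]
Since $j'=j+1+b_*$, the right side has negligible $Q$-mean, by Lemma \ref{Le_Defect} and Proposition \ref{Prop_NoReturn}. Both $\nu$ and $I$ have mass at most one. Therefore $|\nu(F^Y)-I(F^Y)|$, $1-\nu(1)$ and $1-I(1)$ all have negligible $Q$-mean.

Now average (\ref{value}) over $\eta$ and $s$, and use Lemma \ref{Le_Replica}. We find that $Q(F)$ differs by a negligible amount, uniformly in $\Phi$, from the integral of $F^Y$ over $\{\tau_0\le N\}$, where $Y$ is a fresh walk started at $Z$. In other words, on $\{\tau_0\le N\}$ the laws of
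\[
\big(\tau_0,\,X[\tau_J,\tau_J+N]\big)\qquad\text{and}\qquad\big(\tau_0,\,Y[\tau^Y_J,\tau^Y_J+N]\big)
\]
are at negligible total variation distance. Couple them maximally given $\tau_0$, and extend the coupling by conditional laws to $X$ and to $(Z,Y)$. Outside a negligible event, on $\{\tau_0\le N\}$ we also have $\tau_J-\tau_0\le N^{1-\alpha}$ by (\ref{fast}), and $\tau^Y_J\le N^{1-\alpha/2}$ by Lemma \ref{Le_Defect}. Replacing $Y$ by $Y-Z$ gives the proposition.\qed

\section{Comparison of scales}\label{S_Scales}

In this section $c_0$ denotes the constant $c$ of Proposition \ref{Prop_Main}, and $\kappa=\min(c_0/20,\eps/10)$. We write $E_0$ for expectation under $P_0$.

Fix $N$ and $\ell_0$ as in that proposition. Let $(T_i,Z_i)_{i\ge1}$ be independent copies of $(\tau(\ell),Z)$, and put
\[
U_k=\sum_{i\le k}Z_i,\qquad\Theta_k=\sum_{i\le k}(T_i\wedge N).
\]

\begin{lemma}\label{Le_Concat}
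Let $m\le N^{c_0}/2$ and $\delta=mN^{1-c_0}$. The walk $X$ can be coupled with $(T_i,Z_i)_{i\le m}$ so that the following holds outside an event of probability $mN^{-c_0}$. For every $t\le N/2$, either $\Theta_m\le t+\delta$, or there is $k<m$ with
\[
|X_t-U_k|\le\ell',\qquad\Theta_k-\delta\le t\le\Theta_{k+1}+\delta .
\]
\end{lemma}

\begin{proof}
Put $X^0=X$. Apply the coupling of Proposition \ref{Prop_Main} to $X^k$ to obtain $(T_{k+1},Z_{k+1})$ and the next walk $X^{k+1}$. The pairs obtained in this way are i.i.d. Suppose that none of the $m$ couplings fails.

Put $t_0=t$. If $X^k$ has left $V_{\ell'}$ by time $t_k\le N$, then $T_{k+1}\le N$, and there is $t_{k+1}\ge0$ with
\[
X^k_{t_k}=Z_{k+1}+X^{k+1}_{t_{k+1}},\qquad|t_{k+1}-t_k+T_{k+1}|\le N^{1-c_0}.
\]
So, as long as this procedure runs, $X_t=U_k+X^k_{t_k}$ and $|t_k-t+\Theta_k|\le kN^{1-c_0}$. In particular $t_k\le N$. If it runs for $m$ steps, then $\Theta_m\le t+\delta$. Otherwise it stops at some $k<m$ with $|X^k_{t_k}|\le\ell'$ and $t_k\le T_{k+1}\wedge N+N^{1-c_0}$.
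\end{proof}

\begin{lemma}\label{Le_Compare}
Let $n$ and $K$ be large, with $K\le n^\kappa$. Let $\ell_0\ge(4n)^{2/d+\eps}$ and $L=K\ell_0$, and suppose that $p=P_0(\tau(L)\le n)\ge1/K$. Then
\[
\Psi K^2\,E_0[\tau(\ell_0)\wedge n]\le E_0[\tau(L)\wedge2n]+n^{1-10\kappa},
\]
where $\Psi=\max\big(cp^2,\ 1-C\sqrt{1-p}-C/K\big)$.
\end{lemma}

\begin{proof}
Since $p>0$, we have $L\le n$. Apply Lemma \ref{Le_Concat} with $N=4n$ and $m=\lceil K^3\rceil$, and call the complement of its exceptional event good. We have $mN^{-c_0}\le K^{-2}$ and $2\delta\le n^{1-10\kappa}$.

Let $k_L$ be the first $k$ with $|U_k|>L-\ell'$. On the good event, if $\tau(L)\le2n$, the lemma with $t=\tau(L)$ gives
\[
\Theta_{k_L\wedge m}\le\tau(L)+\delta .
\]
Let $k'$ be the minimum of $k_L$, $m$, and the first $k$ with $\sum_{i\le k}(T_i\wedge n)>n+\delta$. The sum $\sum_{i\le k'}(T_i\wedge n)$ never exceeds $2n+\delta$. On the good event it is at most $\tau(L)\wedge2n+\delta$. By Wald's identity, and since $\tau(\ell)\ge\tau(\ell_0)$,
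\[
E[k']\;E_0[\tau(\ell_0)\wedge n]\le E_0[\tau(L)\wedge2n]+2\delta .
\]

On the intersection of the good event with $\{\tau(L)\le n\}$ we have $k'=k_L\wedge m$. This intersection has probability at least $p-K^{-2}$. By Lemma \ref{Le_RW}, $P(k_L\le sK^2)\le Cs$. Taking $s$ to be a small multiple of $p$ gives $E[k']\ge cp^2K^2$. The same lemma and the Cauchy--Schwarz inequality give
\[
E[k']\ge E[k_L]-\frac{E[k_L^2]}m-\big(E[k_L^2]\,(1-p+K^{-2})\big)^{1/2}\ge K^2\big(1-C\sqrt{1-p}-C/K\big).\qedhere
\]
\end{proof}

For $D\ge1$ and $i=1,2$ we define the normalized, truncated mean exit times
\[
f^i_D(u)=\frac1u\,E_0\big[\tau(\sqrt{Du})\wedge u^{1+i\kappa}\big].
\]
Call the pair $(D,u)$ \emph{admissible} if $D\ge\max(1,u^{4/d+3\eps-1})$. If $(D,u)$ is admissible and $1\le v\le u$, then so is $(D,v)$. If $d\ge5$ and $\eps=1/15$, every pair with $D,u\ge1$ is admissible.

\begin{lemma}\label{Le_Descent}
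There is $C_1$, and for each $\Lambda\ge1$ there is $C_\Lambda$, such that the following holds. If $(D,u)$ is admissible, $f^1_D(u)\le\Lambda$ and $C_\Lambda\le v\le u^{1/C_1}$, then
\[
f^2_D(v)\le f^1_D(u)+C_\Lambda v^{-\kappa/2}.
\]
\end{lemma}

\begin{proof}
We first make one step. Let $(D,u)$ be admissible with $u$ large and $f^1_D(u)\le\Lambda+1$, and let $u^{1-2\kappa}\le u'\le u^{1-\kappa}$. Apply Lemma \ref{Le_Compare} with
\[
n=u^{1+\kappa}/2,\qquad\ell_0=\sqrt{Du'},\qquad K=\sqrt{u/u'}\in[u^{\kappa/2},u^\kappa].
\]
Admissibility and $\kappa\le\eps/10$ give $\ell_0^2\ge u^{4/d+3\eps-2\kappa}\ge(4n)^{4/d+2\eps}$. By Markov's inequality, $1-p\le2(\Lambda+1)u^{-\kappa}$. Also $(u')^{1+2\kappa}\le n$. Hence, with a constant depending on $\Lambda$,
\[
f^1_D(u')\le f^2_D(u')\le f^1_D(u)+Cu^{-\kappa/2}.
\]
Choose $C_1$ so that every number at least $C_1$ is a product of factors from the interval $[(1-\kappa)^{-1},(1-2\kappa)^{-1}]$. Then $v$ can be reached from $u$ by such steps. The errors sum to at most $Cv^{-\kappa/2}$. For $v$ large this is less than one, so the bound $\Lambda+1$ is preserved along the way.
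\end{proof}

\begin{corollary}\label{Cor_Slow}
There are $D_0$ and $u_0$ such that $f^1_D(u)>1$ for all admissible pairs with $D\ge D_0$ and $u\ge u_0$.
\end{corollary}

\begin{proof}
Fix $v$ so large that Lemma \ref{Le_Descent} with $\Lambda=1$ applies with an error at most one, and that $v^{2\kappa}>2$. Put $u_0=v^{C_1}$ and $D_0=v^{1+4\kappa}$. If $f^1_D(u)\le1$, then $f^2_D(v)\le2$. But the walk needs at least $\sqrt{Dv}\ge v^{1+2\kappa}$ steps to leave $V_{\sqrt{Dv}}$. So $f^2_D(v)=v^{2\kappa}>2$, a contradiction.
\end{proof}

\section{Proofs of Theorems \ref{Th_CLT} and \ref{Th_Low}}\label{S_Final}

If (\ref{exit}) fails, Lemma \ref{Le_Closed} gives Theorem \ref{Th_Low}, and Theorem \ref{Th_CLT} a) with $\sigma=0$. Our proof of part b) uses only part a). So we may assume (\ref{exit}).

\begin{proof}[Proof of Theorem \ref{Th_CLT} a)]
Take $\eps=1/15$. We have $f_1^1\le f_1^2$, and Lemma \ref{Le_Descent} gives $\limsup f_1^2\le\liminf f_1^1$. Hence both functions converge to the same limit $g\in[0,\infty]$. Since $f^1_{D_0}(u)\le D_0f^1_1(D_0u)$, Corollary \ref{Cor_Slow} gives $g\ge1/D_0$. Put
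\[
\sigma^2=\frac1{dg}\le\frac{D_0}d .
\]

Suppose first that $g=\infty$. If $X^{(n)}$ does not tend to zero in probability, there are $a,p>0$ such that $P_0(\tau(a\sqrt n)\le n)\ge p$ for infinitely many $n$. For these $n$, apply Lemma \ref{Le_Compare} with $K=n^\kappa$ and $\ell_0=an^{1/2-\kappa}$. It gives $E_0[\tau(\ell_0)\wedge n]\le C(a,p)\,\ell_0^2$. Since $\ell_0^{2+2\kappa}\le n$ for large $n$, it follows that $\liminf f^1_1<\infty$. This contradicts $g=\infty$.

Now suppose that $g<\infty$, and fix a time horizon $h$. Put $N=2hn$, and define $u$ by $u^{1+2\kappa}=N$. Apply Lemma \ref{Le_Concat} with $\ell_0=\sqrt u$ and $m=\lceil2N/(gu)\rceil$. Then $mN^{-c_0}\to0$ and $\delta=o(N)$. Since $u\le\ell^2\le(1+o(1))u$,
\[
uf^1_1(u)\le E[T_1\wedge u^{1+\kappa}]\le E[T_1\wedge N]\le\ell^2f_1^2(\ell^2).
\]
So both expectations equal $(g+o(1))u$. The variance of $\sum_{i\le m}(T_i\wedge u^{1+\kappa})$ is $O(mu^{2+\kappa})=o(N^2)$. The rest of $\Theta_m$ is nonnegative, with mean $o(mu)=o(N)$. By Kolmogorov's inequality,
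\[
\frac1N\max_{k\le m}|\Theta_k-kgu|\to0\quad\text{in probability.}
\]
Hence, with probability tending to one, every $t\le hn$ has an index $k<m$ with $|X_t-U_k|\le\ell'=o(\sqrt n)$, and $k=t/(gu)+o(m)$ uniformly in $t$.

The steps $Z_i$ have a $\G$-invariant law and length $(1+o(1))\sqrt u$. So they are centered, with covariance $(1+o(1))(u/d)\,\mathrm{Id}$. By Donsker's theorem for triangular arrays, $t\mapsto n^{-1/2}U_{\lfloor nt/(gu)\rfloor}$ converges to $\sigma B$ on $[0,2h]$. Therefore $X^{(n)}$ converges to $\sigma B$ on $[0,h]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th_CLT} b)]
Let $G$ be a continuous functional on $C([0,h],\mathbb R^d)$ with $|G|\le1$. Let $\xi_n(\omega)$ be the average over $x\in V_{n^\beta}$ of the $P_{\omega,x}$-expectation of $G(X^{(n)}-X_0^{(n)})$. By part a), the mean of $\xi_n$ converges to $E[G(\sigma B)]$.

Two disjoint paths have the same annealed probability in a common environment as in two independent environments. So the variance of $\xi_n$ is at most twice the probability that two fresh walks, started at independent uniform points of $V_{n^\beta}$, meet within $\lceil hn\rceil$ steps. This probability is at most $C(h)\,n^{2-\beta d}$.

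Take $n_k=k^a$ with an integer $a>1/(\beta d-2)$. By the Borel--Cantelli lemma, $\xi_{n_k}$ converges almost surely, simultaneously for a countable convergence determining family of functionals $G$. This proves the claim along $(n_k)$, since $|X_0|\le n^\beta=o(\sqrt n)$. Finally $n_{k+1}/n_k\to1$. So for $n_k\le n\le n_{k+1}$ the two initial laws are at total variation distance $o(1)$, and the two scalings differ by factors tending to one. The claim follows for all $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th_CLT} c)]
Take $\eps=1/15$ and $\ell_0=N^{7/15}$ in Section \ref{S_Annulus}. Since $g<\infty$ and $\ell^{2+2\kappa}\le N/4$, Markov's inequality gives $P_0(\tau_0>N/4)\le2g\,\ell^{-2\kappa}$ for $N$ large, depending on $\mu$. By (\ref{fast}) and Proposition \ref{Prop_NoReturn}, the probability that $X$ visits $R_0$ during $[N/2,N]$ is then at most $N^{-c}$. This is summable along $N=2^k$. Every visited site belongs to $R_0$ for all large $N$, so it is visited only finitely often.
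\end{proof}

\begin{proof}[Proof of Theorem \ref{Th_Low}]
Let $\eps\le1/15$. We claim that for $n$ large,
\begin{equation}\label{low}
P_0\big(\tau(n^{2/d+2\eps})\le n\big)\le n^{-\kappa/10}.
\end{equation}
Suppose not. Lemma \ref{Le_Compare}, with $K=n^\kappa$ and $\ell_0=n^{2/d+2\eps-\kappa}$, gives
\[
E_0[\tau(\ell_0)\wedge n]\le Cn^{1+\kappa/5-2\kappa}\le u:=n^{1-3\kappa/2}.
\]
Put $D=\ell_0^2/u=n^{4/d+4\eps-1-\kappa/2}$. Since $d\le4$, the pair $(D,u)$ is admissible, and both $D$ and $u$ tend to infinity with $n$. Also $u^{1+\kappa}\le n$, so $f^1_D(u)\le1$. This contradicts Corollary \ref{Cor_Slow}, and (\ref{low}) follows.

By the Borel--Cantelli lemma along $n=2^k$, almost surely $\max_{t\le n}|X_t|\le(2n)^{2/d+2\eps}$ for all large $n$. Since $\eps$ is arbitrary, the theorem follows.
\end{proof}

\appendix
\section{Two elementary facts}

\begin{lemma}\label{Le_Closed}
If (\ref{exit}) fails, then $\sup_n|X_n|<\infty$, $P_0$-a.s.
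\end{lemma}

\begin{proof}
A Markov chain which stays in a finite set with positive probability has a finite nonempty closed set. So there is a deterministic finite set $H\neq\emptyset$ which is closed for $\omega$ with probability $p>0$. This event depends only on $\omega|_H$. Let $a$ be an integer larger than the diameter of $H$, and let $e$ be a lattice unit vector.

At the first time that $X\cdot e=ka$, translate $H$ so that one of its points with minimal $e$-coordinate lies at the position of the walker. The environment on this translate has not been used yet. So, given the past, the translate is closed with probability $p$, and then level $(k+1)a$ is never reached. Hence $P_0(\sup_nX_n\cdot e\ge ka)\le(1-p)^k$.
\end{proof}

\begin{lemma}\label{Le_RW}
Let $K\ge4$ and $\ell_0\le\ell'\le(1+1/K)\ell_0$. Let $U$ be a random walk from $0$ with centered i.i.d.\ steps of length between $\ell_0$ and $\ell'$. Let $k_L$ be the first $k$ with $|U_k|>K\ell_0-\ell'$. Then, for all $s>0$,
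\[
E[k_L]\ge K^2(1-C/K),\qquad E[k_L^2]\le2K^4,\qquad P(k_L\le sK^2)\le Cs .
\]
\end{lemma}

\begin{proof}
The process $|U_k|^2-kE|U_1|^2$ is a martingale. Optional stopping gives the first bound. It also shows that the mean exit time is at most $K^2$ from every starting point in the ball. By the Markov property this gives the second bound. The third is Doob's inequality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} Baur, E., An invariance principle for a class of non-ballistic random walks in random environment. \emph{Probab. Theory Related Fields} \textbf{166} (2016), pp. 463--514.

\bibitem{BB} Baur, E. and Bolthausen, E., Exit laws from large balls of (an)isotropic random walks in random environment. \emph{Ann. Probab.} \textbf{43} (2015), pp. 2859--2948.

\bibitem{BS} Bolthausen, E. and Sznitman, A.S., On the static and dynamic points of view for certain random walks in random environment. \emph{Methods Appl. Anal.} \textbf{9} (2002), pp. 345--375.

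\bibitem{BSZ} Bolthausen, E., Sznitman, A.S. and Zeitouni, O., Cut points and diffusive random walks in random environment. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{39} (2003), pp. 527--555.

\bibitem{BZ} Bolthausen, E. and Zeitouni, O., Multiscale analysis of exit distributions for random walks in random environments. \emph{Probab. Theory Related Fields} \textbf{138} (2007), pp. 581--645.

\bibitem{BK} Bricmont, J. and Kupiainen, A., Random walks in asymmetric random environments. \emph{Comm. Math. Phys.} \textbf{142} (1991), pp. 345--420.

\bibitem{EK} Elboim, D. and Kozma, G., Once-reinforced random walk in high dimensions. arXiv:2601.17972 (2026).

\bibitem{ES} Elboim, D. and Sly, A., Infinite cycles in the interchange process in five dimensions. arXiv:2211.17023 (2022).

\bibitem{Ka} Kalikow, S.A., Generalized random walk in a random environment. \emph{Ann. Probab.} \textbf{9} (1981), pp. 753--768.

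\bibitem{La} Lawler, G.F., Weak convergence of a random walk in a random environment. \emph{Comm. Math. Phys.} \textbf{87} (1982), pp. 81--87.

\bibitem{O1} OpenAI, A directional zero--one law under strict ellipticity. Preprint, \texttt{github.com/openai/math} (2026).

\bibitem{O2} OpenAI, Directional transience implies ballisticity. Preprint, \texttt{github.com/openai/math} (2026).

\bibitem{SZ} Sznitman, A.S. and Zeitouni, O., An invariance principle for isotropic diffusions in random environment. \emph{Invent. Math.} \textbf{164} (2006), pp. 455--567.

\bibitem{TV} Tao, T. and Vu, V.H., \emph{Additive Combinatorics}. Cambridge University Press (2006).

\bibitem{ZM} Zerner, M.P.W. and Merkl, F., A zero-one law for planar random walks in random environment. \emph{Ann. Probab.} \textbf{29} (2001), pp. 1716--1732.

\end{thebibliography}
\end{document}
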